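\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GamL}{\Gamma\mathrm{L}}
\newcommand{\PGamL}{\mathrm{P}\Gamma\mathrm{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

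\begin{document}

\title[The non-coprime $k(GV)$ problem]{Completely reducible modules and the non-coprime $k(GV)$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\neq 0$ be a finite faithful completely reducible module for a
finite group $G$. We prove that $G$ has fewer than $|V|$ conjugacy
classes, which answers a question of Guralnick and Mar\'oti. We also
prove that $k(GV)\leq |V|$ unless an irreducible summand of $V$ is
induced either from the natural module of a group between $\GL_d(q)$
and $\GamL_d(q)$ with $d\geq2$, or from one of finitely many primitive
modules. If $|V|=p^n$ and the prime $p$ is sufficiently large, we obtain
the sharp bound $k(GV)\leq (p^2+p-1)^{n/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Write $k(G)$ for the number of conjugacy classes of a finite group $G$.
Let $V$ be a finite faithful $G$-module of characteristic $p$ and let
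$GV$ be the semidirect product. If $p$ does not divide $|G|$, then
$k(GV)\leq |V|$. This is the $k(GV)$ theorem, which is equivalent to
Brauer's $k(B)$ conjecture for $p$-solvable groups. Robinson and Thompson
\cite{RT} proved it for large $p$, and the complete proof is in \cite{S}.

The non-coprime $k(GV)$ problem of Guralnick and Tiep
\cite[Problem~1.1]{GT} asks how much of this survives when $V$ is only
assumed to be completely reducible. The inequality itself can fail, since
\begin{equation}\label{eq:agl}
q^d<k(\AGL_d(q))<q^{d+1}/(q-1)\qquad (d\geq 2)
\end{equation}
by \cite{FG2}. Guralnick and Mar\'oti \cite{GuMa} singled out three
questions. Is there a universal constant $c$ with
$k(GV)\leq c^{\dim V}|V|$? Can one take $c=1$ in most cases? Is it always
true that $k(G)\leq |V|$?

For $p$-solvable groups the first question was answered by Kov\'acs and
Robinson \cite{KR}. For arbitrary groups, Liebeck and Pyber \cite{LP}
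proved that $k(G)\leq |V|^{10}$, and a theorem of Mar\'oti \cite{Ma}
gives $k(GV)\leq |V|^6$ when $V$ is irreducible. Bounds linear in $|V|$
are known for many almost quasisimple groups \cite{GT}, for primitive
groups with nilpotent generalized Fitting subgroup \cite{GuMa}, and for
classical groups on their natural modules \cite{FG2}. For imprimitive
modules there are conditional results in \cite{Ke} and
\cite[Theorem~1.4]{GuMa}. Hung, Mar\'oti and Mart\'{\i}nez Madrid
\cite{HMM} considered full wreath products $X\wr P$ with $P$ semiprimitive
of degree $n$, with the bound $k(X)^n$ for large $n$ or $k(X)$.

Our first result answers the third question.

\begin{thm}\label{thm:A}
If $V\neq 0$ is a finite faithful completely reducible module for a finite
group $G$, then $k(G)<|V|$.
\end{thm}

Singer cycles show that this is best possible. As noted in \cite{GuMa},
even the coprime case was known only as a consequence of the $k(GV)$
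theorem. We do not use that theorem.

To state the result on $k(GV)$ we need some terminology. A
\emph{primitive pair} $(H,W)$ consists of a finite $\FF_p$-space
$W\neq0$ and an irreducible primitive subgroup $H$ of $\GL(W)$. Every
irreducible $\FF_pG$-module is a direct sum of subspaces which $G$
permutes transitively, such that the stabilizer of one of them, $W$,
induces a primitive group $H$ on it. We then say that the module is
\emph{induced from} $(H,W)$. The pair is \emph{general linear} if
$W=\FF_q^d$ with $d\geq 2$ and $\GL_d(q)\leq H\leq \GamL_d(q)$.

\begin{thm}\label{thm:B}
There is an absolute constant $C$ with the following property. Let
$V=V_1\oplus\cdots\oplus V_r$ be a faithful $\FF_pG$-module, where $V_i$
is irreducible, induced from the primitive pair $(H_i,W_i)$, and of order
$|W_i|^{n_i}$. Then $k(GV)\leq\prod_{i}\mu_i^{n_i}$, where
\[
\mu_i=\begin{cases}
|W_i|^2&\text{if } |W_i|<C,\\
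k(\AGL_d(q))&\text{if } |W_i|=q^d\geq C\text{ and }(H_i,W_i)\text{ is general linear},\\
|W_i|&\text{otherwise.}
\end{cases}
\]
\end{thm}

Thus every failure of $k(GV)\leq|V|$ comes from a general linear pair or
from one of finitely many other pairs. The value of $\mu_i$ for general
linear pairs cannot be lowered, even for irreducible $V$, since
$k(\AGL_d(q)\wr C_n)\geq k(\AGL_d(q))^n/n$. We obtain the following
answers to the first two questions, with dimensions taken over the prime
field.

\begin{cor}\label{cor:C}
Let $V$ be a faithful completely reducible $G$-module of order $p^n$. Then
$k(GV)\leq C^n|V|$. If $p\geq C$, then the following also hold.
\begin{enumerate}[\rm(i)]
\item $k(GV)\leq |V|$ unless some irreducible summand of $V$ is induced
from a general linear pair. In particular $k(GV)\leq|V|$ if $G$ is
$p$-solvable.
\item $k(GV)\leq (p^2+p-1)^{n/2}$, with equality when $GV$ is a direct
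power of $\AGL_2(p)$.
\end{enumerate}
\end{cor}

We have not computed $C$, and we do not determine the best values of
$\mu_i$ for the pairs with $|W_i|<C$. Both theorems depend on the
classification of finite simple groups.

Malle and Robinson \cite{MR} conjectured that a $p$-block whose defect
groups have sectional rank $r$ has at most $p^r$ simple modules, and they
proved this for $p$-solvable groups. Theorem~\ref{thm:A} gives their
conjecture for all groups with $F^*(G)=O_p(G)$.

\begin{cor}\label{cor:D}
If $P=O_p(G)\neq1$ contains its centralizer in $G$, then
$k(G/P)<|P:\Phi(P)|$. In particular $G$ has fewer than $|P:\Phi(P)|$
simple modules in characteristic $p$.
\end{cor}

The main obstacle in the imprimitive case is that $G$ may meet the base
group of a wreath product in a complicated subdirect product.
Section~\ref{sec:wreath} proves a counterpart of the bound in \cite{HMM}
which allows this and places no condition on the top group. Like Keller
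\cite{Ke}, who reduced the coprime problem to primitive modules for large
$p$, we count the classes of the base group fixed by an element. The new
point is to apply the bound of \cite{GaMa} for permutation groups only to
pointwise stabilizers, whose indices pay for it.
Sections~\ref{sec:simple} and~\ref{sec:prim} contain explicit estimates
for primitive groups, and Theorem~\ref{thm:A} is proved in
Section~\ref{sec:kG}. Large primitive modules are treated in
Section~\ref{sec:large}, and Theorem~\ref{thm:B} is deduced in
Section~\ref{sec:kGV}.

\section{Bounding $k(G)$ for subgroups of $X\wr\SSS_n$}\label{sec:wreath}

We use without comment the inequalities $k(G)\leq|G:H|k(H)$ for $H\leq G$
and $k(G)\leq k(B)k(G/B)$ for $B\trianglelefteq G$. We also use
$k(G)\leq\sum_\theta k(G_\theta/B)$, where $\theta$ runs over
representatives of the $G$-orbits on $\Irr(B)$; here equality holds if $B$
is abelian and complemented. See \cite{Ga}.

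For $B\trianglelefteq G$ and $x,y\in G$, put
\[
c_B(x,y)=\frac{|\{(a,b)\in xB\times yB: ab=ba\}|}{|B|},\qquad k_x(B)=c_B(x,1).
\]

\begin{lem}\label{lem:count}
\begin{enumerate}[\rm(i)]
\item $k_x(B)$ is the number of $B$-classes in $xB$, the number of
$x$-invariant classes of $B$, and the number of $x$-invariant members of
$\Irr(B)$. Moreover $c_B(x,y)\leq\min\{k_x(B),k_y(B)\}\leq k(B)$.
\item $k(G)=|G:B|^{-1}\sum c_B(x,y)$, summed over the commuting pairs
$(xB,yB)$ of $G/B$.
\item If $D\leq B$ and $D\trianglelefteq G$, then
\[
c_B(x,y)\leq c_{B/D}(xD,yD)\max_{a\in xB,\ b\in yB}c_D(a,b).
\]
In particular $k_x(B)\leq k_x(B/D)\max_{a\in xB}k_a(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements of a coset of $B$ which commute with a given $a$ form either
the empty set or a coset of $\bC_B(a)$. This gives the inequalities in
(i). Counting the commuting pairs in $xB\times B$ by their first or second
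entry gives the first two descriptions of $k_x(B)$, and Brauer's
permutation lemma gives the third (compare \cite[Section~2]{Ke}). Part
(ii) holds because $G$ has $|G|k(G)$ commuting pairs. For (iii), group the
pairs by their images modulo $D$.
\end{proof}

We record three consequences of (i) and (ii). Let $c=|G:B|$, let $xB$ run
over representatives of the classes of $G/B$, and let $\cB$ be a normal
subset of $G/B$. Then
\begin{align}
k(G)&\leq\sum_{xB}k_x(B),\label{eq:sum}\\
k(G)&\leq\frac{|\cB|^2}{c}\,k(B)+2\sum_{xB\notin\cB}k_x(B),\label{eq:split}\\
k(G)&\leq\frac1c\,k(B)+\Big(1-\frac1c\Big)(c+1)\max_{x\notin B}k_x(B).\label{eq:convex}
\end{align}

\begin{defn}\label{def:adm}
Let $X$ be a finite group and $R\trianglelefteq X$. A subgroup $D\leq X^m$
is \emph{admissible} if it contains $R^m$ and each of its coordinate
projections is subnormal in $X$. Let $s=s(X,R)$ be the maximum of $k(N)$
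over the subnormal subgroups $N$ of $X$ containing $R$. Let $t=t(X,R)$ be
the supremum of $k_y(D)^{1/m}$ over all $m\geq2$, all admissible
$D\leq X^m$, and all $y\in X\wr\SSS_m$ which normalize $D$ and induce an
$m$-cycle.
\end{defn}

If $D$ is admissible and $\Delta$ is a set of coordinates, then both
$D\cap X^\Delta$ and the projection of $D$ to $X^\Delta$ are admissible.
Hence $k(D)\leq s^m$, and so $t\leq s$.

\begin{thm}\label{thm:wreath}
If $G\leq X\wr\SSS_n$ and $G\cap X^n$ is admissible, then
\[
k(G)\leq\max\{s,\ s/2+1.21\,t\}^n.
\]
\end{thm}

\begin{proof}
Let $B=G\cap X^n$, let $T=G/B$ act on $\Omega=\{1,\dots,n\}$, and let $M$
be the maximum in the statement. Suppose that $xB$ and $yB$ commute and
have exactly $r$ common fixed points. We claim that
\begin{equation}\label{eq:pair}
c_B(x,y)\leq s^rt^{n-r}.
\end{equation}
Let $\Delta_1,\Delta_2,\dots$ be the orbits of $\langle x,y\rangle$, and
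let $B_j$ consist of the elements of $B$ which are trivial on
$\Delta_1\cup\dots\cup\Delta_j$. Then $D_j=B_{j-1}/B_j$ is an admissible
subgroup of $X^{\Delta_j}$. By Lemma~\ref{lem:count}(iii), applied in
$\langle B,x,y\rangle$, it suffices to bound $c_{D_j}(a,b)$ for $a\in xB$
and $b\in yB$. If $|\Delta_j|=1$, this number is at most $s$. Otherwise,
since a transitive abelian group is regular, one of $a,b$, say $a$, has no
fixed point on $\Delta_j$. Filtering $D_j$ in the same way along the
cycles of $a$ gives $c_{D_j}(a,b)\leq k_a(D_j)\leq t^{|\Delta_j|}$. This
proves \eqref{eq:pair}.

Expand $s^r=((s-t)+t)^r$ as a sum over the sets $S$ of common fixed
points. Write $T_{(S)}$ for the pointwise stabilizer of $S$.
Lemma~\ref{lem:count}(ii) gives
\[
k(G)\leq\sum_{S\subseteq\Omega}(s-t)^{|S|}t^{n-|S|}\frac{k(T_{(S)})}{|T:T_{(S)}|}.
\]
Put $\gamma=5^{1/3}<1.71$. A permutation group moving $j$ points has at
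most $\gamma^j$ classes, by \cite[Theorem~1.1]{GaMa} for $j\geq4$ and
trivially for $j\leq3$. Thus $k(G)\leq\Phi(T,\Omega)$, where for
$P\leq\SSS_n$ and $U\subseteq\Omega$ we set
\[
\Phi(P,U)=\sum_{S\subseteq U}(s-t)^{|S|}t^{|U|-|S|}\,
\frac{\gamma^{|U\cap\supp P_{(S)}|}}{|P:P_{(S)}|}.
\]
Here $\supp$ denotes the set of moved points. We show by induction on
$|U|$ that $\Phi(P,U)\leq M^{|U|}$ for all $P$. This is clear for empty
$U$. Take $\omega\in U$ and put $U'=U\setminus\{\omega\}$. If $P$ fixes
$\omega$, then $\Phi(P,U)=s\,\Phi(P,U')$. Otherwise $|P:P_\omega|\geq2$,
and separating the sets $S$ which contain $\omega$ from the others gives
\[
\Phi(P,U)\leq\frac{s-t}{2}\,\Phi(P_\omega,U')+\gamma t\,\Phi(P,U').
\]
Since $(s-t)/2+\gamma t\leq M$, the induction is complete.
\end{proof}

To estimate $t$, let $\kappa(X)$ be the product of the numbers $k(S)$ over
the composition factors $S$ of $X$, counted with multiplicity. Then
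$k(X)\leq\kappa(X)\leq|X|$, and $\kappa$ does not increase on passing to a
subnormal subgroup or a quotient. The first bound in (ii) below is due to
Keller \cite[Section~4]{Ke}.

\begin{lem}\label{lem:cycle}
Let $D\leq X^m$ and $y$ be as in Definition~\ref{def:adm}. Let $Y$ be the
first projection of $D$, and let $N\trianglelefteq Y$ be the intersection
of $D$ with the first factor of $X^m$.
\begin{enumerate}[\rm(i)]
\item $k_y(D)\leq\kappa(Y)\leq\kappa(X)$.
\item If $m=2$, then $k_y(D)\leq k(N)k(Y/N)$ and $k_y(D)\leq w\,|Y:N|$,
where $w$ is the number of $Y$-orbits on $\Irr(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose a series of characteristic subgroups of $Y$ with
characteristically simple factors, and transport it to the other
projections by the powers of $y$. Intersecting the products of
corresponding terms with $D$ gives a $y$-invariant normal series of $D$.
The factor $\bar D$ corresponding to a factor $S^a$ of $Y$, with $S$
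simple, embeds in $(S^a)^m$ with normal projections. Each $b\in yD$
permutes the $m$ coordinates cyclically.

If $S$ is abelian, then $k_b(\bar D)=|\bC_{\bar D}(b)|\leq|S|^a$.
Otherwise $\bar D$ is a direct power of $S$. Every $b$-orbit on its simple
factors contains one which projects nontrivially to the first coordinate,
and there are at most $a$ such factors. So $k_b(\bar D)\leq k(S)^a$ in
both cases, and Lemma~\ref{lem:count}(iii) applies.

(ii) We have $Q=D/(N\times N^y)\cong Y/N$, and
$k_b(N\times N^y)\leq k(N)$ for $b\in yD$. This gives the first bound. A
$y$-invariant character of $D$ which lies over an orbit
$\mathcal O\subseteq\Irr(N)$ lies over $\mathcal O\times\mathcal O^y$. On
this set $Q$ has at most $|\mathcal O|$ orbits, with stabilizers of order
at most $|Q|/|\mathcal O|$. So at most $|Q|$ irreducible characters of $D$
lie over it.
\end{proof}

\section{Semilinear groups and almost simple groups}\label{sec:simple}

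In this section we bound the class numbers of the groups from which
primitive linear groups are built. Let $q=p^f$ and
$\pi_d(q)=(q^d-1)/(q-1)$. By \cite[Theorem~1.2]{GuMa},
\begin{equation}\label{eq:meta}
k(N\FF_q)\leq q\quad\text{for } N\leq\GamL_1(q),\ q\neq4.
\end{equation}
For $q=4$ the bound is $5$. It follows that $k(N)<q$ for all
$N\leq\GamL_1(q)$ and all $q$, the case $q=4$ being clear.

For $d\geq2$ we use the following facts from \cite[Section~3.2]{FG1}.
First, $k(\GL_d(q))<q^d$. If $\SL_d(q)\leq N_0\leq\GL_d(q)$ has index $j$
in $\GL_d(q)$, then
$k(N_0)=j^{-1}\sum_{c\mid(j,d)}\phi_2(c)k(\GL_{d/c}(q))$, where
$\phi_2\geq0$ satisfies $\sum_{c\mid n}\phi_2(c)=n^2$. Consequently
\begin{equation}\label{eq:index}
j\,k(N_0)\leq q^d-1+\big((j,d)^2-1\big)(q^{d/2}-1).
\end{equation}
Second, $k(\SL_d(q))\leq b(q)q^{d-2}$, where $b(q)=\min\{5q/2,\,q+4\}$.
Third,
\begin{equation}\label{eq:pgl}
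|\PGL_d(q):Y_0|\,k(Y_0)\leq(q+5)q^{d-2}
\end{equation}
whenever $\PSL_d(q)\leq Y_0\leq\PGL_d(q)$. We also need a form of Shintani
descent.

\begin{lem}\label{lem:shintani}
If the field automorphism attached to $x\in\GamL_d(q)$ has fixed field
$\FF_{q_0}$, then $k_x(\SL_d(q))\leq k(\SL_d(q_0))$.
\end{lem}

\begin{proof}
Replacing $x$ by a power, assume that $x=g\phi$, where $g\in\GL_d(q)$ and
$\phi$ is the $q_0$-Frobenius map. Write $q=q_0^o$ and
$\mathbf S=\SL_d(\overline{\FF}_p)$. In
$\GL_d(\overline{\FF}_p)\rtimes\langle\phi\rangle$, count the
$\mathbf S$-orbits on commuting pairs
$(u,v)\in g\phi\mathbf S\times\phi^o\mathbf S$. The first coset contains
$z\phi$ for some scalar $z$, and $\mathbf S$ is transitive on each coset
by Lang's theorem. Taking $v=\phi^o$ shows that there are $k_x(\SL_d(q))$
orbits. Taking $u=z\phi$ shows that they correspond to the
$\SL_d(q_0)$-classes in one coset of $\SL_d(q_0)$. Now use
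Lemma~\ref{lem:count}(i).
\end{proof}

\begin{lem}\label{lem:SL}
Let $d\geq2$, $W=\FF_q^d$ and $\SL_d(q)\leq N\leq\GamL_d(q)$. Let $Y$ be
the image of $N$ in $\PGamL_d(q)$.
\begin{enumerate}[\rm(i)]
\item $k(N)<q^d$.
\item $k(Y)\leq2\pi_d(q)$.
\item If $q^d$ is sufficiently large and $N\neq\GL_d(q)$, then
$k(NW)\leq q^d$.
\end{enumerate}
\end{lem}

\begin{proof}
For every proper subfield $\FF_{q_0}$ of $\FF_q$ we have
\begin{equation}\label{eq:num}
(f+1)(q_0-1)b(q_0)q_0\leq2q^2.
\end{equation}
Indeed, this follows from $(f+1)(\sqrt q+3)\leq2q$ unless
$q\in\{4,8,16\}$, and in those cases the left-hand side is at most $30$,
$40$, $480$ respectively.

(i) Let $N_0=N\cap\GL_d(q)$ have index $j$ in $\GL_d(q)$. As
$j\leq q^{d/2}$, \eqref{eq:index} gives $k(N_0)<q^d$. For
$x\in N\setminus N_0$, Lemmas~\ref{lem:count}(iii) and~\ref{lem:shintani}
give
\begin{equation}\label{eq:coset}
k_x(N_0)\leq(q_0-1)b(q_0)q_0^{d-2}.
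\end{equation}
So $(f+1)k_x(N_0)\leq q^d$ by \eqref{eq:num}, and we apply
\eqref{eq:convex}.

(ii) Let $Y_0=Y\cap\PGL_d(q)$. Then $k(Y_0)\leq2\pi_d(q)$, by
\eqref{eq:pgl} if $q\geq3$ and by (i) if $q=2$. For
$x\in Y\setminus Y_0$ we get $k_x(Y_0)\leq(d,q_0-1)k(\SL_d(q_0))$ as
before. If $d\geq3$, then $(f+1)k_x(Y_0)\leq2q^{d-1}$ by \eqref{eq:num}.
If $d=2$, then $k_x(Y_0)$ is at most $q_0+1$ for even $q$ and at most
$2(q_0+4)$ for odd $q$. So $(f+1)k_x(Y_0)\leq2(q+1)$ unless
$q\in\{9,25\}$, and again \eqref{eq:convex} applies. For $q=25$ it gives
$k(Y)\leq(30+3\cdot18)/2<52$, and for $q=9$ we have $k(Y)\leq13$ by
\cite{Atlas}.

(iii) We extend the recursion in \cite[Section~3.2]{FG2}. Let
$c=|N:N_0|$. Then $cj\geq2$, and so $q\geq3$. Let $N^{(i)}$ be the group
between $\SL_i(q)$ and $\GamL_i(q)$ which has the same image as $N$ in
$\GamL_i(q)/\SL_i(q)\cong\GamL_1(q)$. The group $N$ is transitive on the
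nontrivial characters of $W$, with stabilizer $N^{(d-1)}\FF_q^{d-1}$.
Hence
\[
k(NW)=k(N^{(1)}\FF_q)+\sum_{i=2}^dk(N^{(i)}).
\]
The first term is at most $q+1$. By \eqref{eq:convex}, \eqref{eq:index}
and \eqref{eq:coset} we have $k(N^{(i)})\leq q^i/(cj)+(i+5f/2)q^{i/2}$.
Therefore $k(NW)\leq\frac34q^d+O(d(d+f)q^{d/2})$.
\end{proof}

The next lemma rests on the following consequence of a theorem of Garzoni
and Gill \cite[Theorem~1.2 and Table~1]{GG}. Suppose that $Y_0$ is an
almost simple primitive permutation group of degree $n$ with $k(Y_0)>n$.
Then either its socle is alternating, $M_{12}$, $M_{24}$ or $\Sp_6(2)$, or
$\PSL_m(r)\leq Y_0\leq\PGamL_m(r)$ and $n=\pi_m(r)$.

\begin{lem}\label{lem:as}
Let $Y\leq\PGamL_e(q)$ be almost simple with absolutely irreducible socle
$S$, and put $\pi=\pi_e(q)$.
\begin{enumerate}[\rm(i)]
\item $k(Y)\leq2\pi$, and $k(Y)\leq\pi$ if $S\neq\PSL_e(q)$.
\item If $Y\leq\PGL_e(q)$, then $f(q-1)\kappa(Y)\leq q^{2e}/6$.
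\end{enumerate}
\end{lem}

\begin{proof}
Let $S=\PSL_e(q)$. Then (i) is Lemma~\ref{lem:SL}(ii). In (ii) we have
$\kappa(Y)\leq(q+5)q^{e-2}$ by \eqref{eq:pgl}. This suffices unless
$(e,q)$ is $(2,4)$ or $(3,2)$, where the values $\kappa(Y)=5$ and $6$
suffice. Now let $S\neq\PSL_e(q)$. Then (ii) follows from (i), applied to
$S$, together with
\begin{equation}\label{eq:out}
6f\,|Y\cap\PGL_e(q):S|\leq q^e.
\end{equation}

If $e=2$, Dickson's theorem shows that $q\geq9$, that the index in
\eqref{eq:out} is at most $2$, and that $S$ is $\AAA_5$ or $\PSL_2(q_0)$
with $q_0^2\leq q$. Then $k(Y)\leq7$ or $k(Y)\leq2(q_0+1)$, and both
claims hold.

Let $e\geq3$ and $q^e\leq81$. The possibilities are as follows (see
\cite{BHR,Atlas}).
\begin{itemize}
\item $(e,q)=(4,2)$ and $S$ is $\AAA_5$, $\AAA_6$ or $\AAA_7$. Here
$k(Y)\leq11$ and $|Y:S|\leq2$.
\item $(e,q)=(3,4)$ and $S$ is $\AAA_6$ or $\PSL_2(7)$. Here $k(Y)\leq13$
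and $|Y:S|\leq4$.
\item $(e,q)=(4,3)$ or $(6,2)$, and $S$ is among $\AAA_5,\dots,\AAA_8$,
$\SU_3(3)$, $\SU_4(2)$, $\Sp_6(2)$. Here $k(Y)\leq30$ and $|Y:S|\leq4$.
\end{itemize}
Both claims hold in each case.

Finally let $e\geq3$ and $q^e>81$, so that $\pi\geq31$. Since $S$ acts
nontrivially on the $\pi$ projective points,
$|\mathrm{Out}(S)|\leq3\log_2\pi$ by \cite[Lemma~7.7]{GMP}. In this range
$18f\log_2\pi\leq q^e$, so \eqref{eq:out} holds.

Let $\Omega$ be a shortest $Y$-orbit on points, let $Y_0$ be the
stabilizer of an $S$-orbit in $\Omega$, and put $j=|Y:Y_0|$. As $S$ fixes
no point, a system of maximal blocks in that $S$-orbit gives a faithful
primitive action of $Y_0$, of degree $n$ say. We have $jn\leq|\Omega|$ and
$k(Y)\leq jk(Y_0)$. So we may assume that $k(Y_0)>n$ and apply \cite{GG}.

If $S$ is $M_{12}$, $M_{24}$, $\Sp_6(2)$, or $\AAA_m$ with $m\leq8$, then
$k(Y)\leq30$. If $S=\AAA_m$ with $m\geq9$, then $e\geq m-2$ by
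\cite[5.3.7]{KL}, and $k(Y)\leq k(\SSS_m)\leq2^{m-2}-1\leq\pi$. In the
remaining case $S\cong\PSL_m(r)$, and $k(Y)\leq2|\Omega|$ by
Lemma~\ref{lem:SL}(ii). So we are done unless $Y$ is transitive on points.
In that event, Hering's classification of transitive linear groups
\cite[Appendix~1]{Li} shows that $S$ is $\PSL_e(q)$, $\mathrm{PSp}_e(q)$,
$G_2(q)$ or $\PSL_2(13)$. Only the last is compatible with our
assumptions, and then $k(Y)\leq15$.
\end{proof}

\section{Primitive linear groups}\label{sec:prim}

We now describe the structure of a primitive pair $(H,W)$ and use it to
bound $t(H,1)$. The description is standard; compare \cite{GuMa,GMP}.

\begin{notation}\label{not:prim}
Let $F$ be maximal among the subfields of $\mathrm{End}(W)$ normalized by
$H$. Put $|F|=q=p^f$, $d=\dim_FW$, $A=\bC_H(F)$ and $Z=A\cap F^\times$.
Thus $H\leq\GamL_d(q)$ and $|H:A|$ divides $f$.

Let $J\leq A$ be normal in $H$. Clifford's theorem for the primitive group
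$HF^\times$ shows that the $F$-span $F[J]$ of $J$ is a simple algebra. Its
center is normalized by $H$, and so equals $F$. In particular $F[J]$ is a
full matrix algebra over $F$, and the center of $J$ lies in $Z$.

Choose minimal normal subgroups $J_i/Z$ of $H/Z$ successively, with
$J_i\leq\bC_A(J_1\cdots J_{i-1})$, until $\bC_A(J_1\cdots J_l)=Z$. The
algebras $F[J_i]\cong M_{d_i}(F)$ commute with each other. So $d_i\geq2$
and $d_1\cdots d_l$ divides $d$. The group $A_i=A/\bC_A(J_i)$ embeds in
$\PGL_{d_i}(q)$, and $A/Z$ is a subdirect product of the $A_i$. Each $J_i$
is of one of two types.
\begin{enumerate}[\rm(a)]
\item $U=J_i/Z$ is elementary abelian. Commutation is a nondegenerate
alternating form on $U$, so $|U|=d_i^2=r^{2m}$ for a prime $r$ dividing
$q-1$. Automorphisms of $J_i$ which are trivial on $Z$ and on $U$ are
inner. Hence $A_i$ is an extension of $U$ by a subgroup $K$ of
$\Sp_{2m}(r)$, which is completely reducible on $U$. If $q=3$, then $J_i$
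is extraspecial and $A=H$, so $K$ is an irreducible subgroup of
$\mathrm O^\pm_{2m}(2)$.
\item $J_i=ZL_1\cdots L_a$ for $H$-conjugate components $L_j$ of $H$. Each
$F[L_j]$ is semisimple with center $F$, so $F[L_j]\cong M_e(F)$ and
$d_i=e^a$. The kernel of the action of $A_i$ on $\{L_1,\dots,L_a\}$ has a
normal series with $a$ factors, each an almost simple subgroup of
$\PGL_e(q)$ with absolutely irreducible socle. We call $e$ the
\emph{degree} of $L_j$.
\end{enumerate}
\end{notation}

\begin{prop}\label{prop:t}
For every primitive pair, $1.21\,t(H,1)<(|W|+1)/2$.
\end{prop}

\begin{proof}
As $1.21/\sqrt6<1/2$, Lemma~\ref{lem:cycle}(i) proves the claim whenever
$\kappa(H)\leq|W|^2/6$. So assume that $\kappa(H)>|W|^2/6$. Put $g=f(q-1)$
and write $g\,\kappa(A_i)=\gamma_iq^{2d_i}$.

In type (b), Lemma~\ref{lem:as}(ii) gives
$\gamma_i\leq a!\,6^{-a}q^{2ea-2e^a}\leq1/6$. In type (a) we have
$g\,d_i^2|\Sp_{2m}(r)|\leq q^{2d_i}/6$ unless $(d_i,q)$ is $(2,3)$,
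$(3,4)$, $(4,3)$ or $(8,3)$. To see this, use $g\leq3q^2/8$ and
$d_i^2|\Sp_{2m}(r)|<d_i^{2m+3}$ for $d_i\geq5$, and the exact orders for
$d_i\leq4$. For $(8,3)$, the bound $|K|\leq51840$ still gives
$\gamma_i\leq1/6$. For $(4,3)$, either $K\leq\SSS_5$ and
$\kappa(K)\leq24$, or $K\leq\SSS_3\wr\SSS_2$. In the three remaining
exceptions $g\,\kappa(A_i)$ is therefore at most $48$, $1296$, $2304$
respectively, and $\gamma_i<1$.

If $l\geq1$, then $\kappa(H)\leq\prod_i\gamma_iq^{2d_i}$ and
$\sum_id_i\leq d$. So every $J_i$ is one of the three exceptions and
$\sum_id_i=d$. This means that $l=1$ and $d=d_1$, or that $l=d_1=d_2=2$
and $d=4$. If $l=0$, then $|H|\leq g$. Altogether one of the following
holds.
\begin{itemize}
\item $H\leq\GamL_1(q)$ with $|W|=q\in\{2,3,4,8,16\}$, or $|W|=9$.
\item $|W|=64$ and $|H|=1296$. Here $A/Z$ is $3^2.\SL_2(3)$, of derived
length $4$.
\item $|W|=81$ and $|H|=1152$. Here $H/Z$ is $\SSS_4\times\SSS_4$ or
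$2^4.K$ with $|K|=36$, of derived length $3$.
\item $|W|=81$ and $|H|=2304$. Here $H/Z$ is $2^4.(\SSS_3\wr\SSS_2)$, of
derived length $4$.
\end{itemize}
Let $u$ be the largest value of $k_y(D)$ with $m=2$ in
Definition~\ref{def:adm}. Then $t\leq\max\{u^{1/2},|H|^{1/3}\}$. It is
therefore enough to justify the last row of the following table.
\[
\begin{array}{c|cccccccc}
|W|&2&3&4&8&9&16&64&81\\ \hline
|H|\leq&1&2&6&21&48&60&1296&2304\\
u\leq&1&2&4&13&16&37&648&900
\end{array}
\]
Let $Y$ and $N$ be as in Lemma~\ref{lem:cycle}. The bound
$k_y(D)\leq|Y|$ deals with all $Y$ except those considered below.

Every finite group $Q$ satisfies $k(Q)/|Q|\leq\frac14+\frac{3}{4|Q'|}$, by
counting character degrees. This is at most $5/8$ if $Q$ is not abelian,
and at most $3/8$ if $Q$ is not metabelian. Hence
$k(N)k(Y/N)\leq\frac58|Y|$ unless $N$ and $Y/N$ are both abelian, and
$k(N)k(Y/N)\leq\frac{25}{64}|Y|$ if $Y$ has derived length at least $4$.
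This covers $|Y|\in\{1152,1296,2304\}$.

It also covers $Y=\GamL_1(q)$ with $q=4,8,16$, unless $N=\FF_q^\times$. In
that case the second bound of Lemma~\ref{lem:cycle}(ii) gives $4$, $9$,
$20$ respectively. Finally, if $Y$ is $\SL_2(3)$ or $\GL_2(3)$, then $N$
is one of $1$, $C_2$, $Q_8$, $\SL_2(3)$, $\GL_2(3)$, and
$k(N)k(Y/N)\leq15$.
\end{proof}

\section{Bounding $k(G)$ for completely reducible groups}\label{sec:kG}

This section contains the proofs of Theorem~\ref{thm:A} and
Corollary~\ref{cor:D}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use induction on $|V|$. Subnormal subgroups of $G$ are completely
reducible, by Clifford's theorem. If $V=V_1\oplus V_2$ with nonzero
submodules $V_i$, then
\[
k(G)\leq k(G/\bC_G(V_1))\,k(\bC_G(V_1))<|V_1||V_2|.
\]
So let $V$ be irreducible, induced from $(H,W)$, with $|V|=|W|^n$. Then
$G\leq H\wr\SSS_n$, and the projections of $G\cap H^n$ are normal in $H$.
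If $n\geq2$, then $s(H,1)\leq|W|-1$ by induction, and
Theorem~\ref{thm:wreath} and Proposition~\ref{prop:t} give $k(G)<|W|^n$.

We are left with $(G,V)=(H,W)$, and we use Notation~\ref{not:prim}. The
case $d=1$ was noted after \eqref{eq:meta}. If $d\geq2$ and $l=0$, then
$|H|\leq f(q-1)<q^2$. So let $l\geq1$. By Dickson's theorem, an almost
simple subgroup of $\PGL_2(q)$ has at most $q+(2,q-1)$ classes.

\medskip
I. Suppose that $d=d_1d'$ with $d'\geq2$. The preimage of $A_1$ in
$\GL_{d_1}(q)$ is irreducible, and $\bC_A(J_1)$ is a completely reducible
subgroup of $\GL_{d'}(q)$. By induction
\[
k(H)\leq f\,k(A_1)\,k(\bC_A(J_1))<fq^{d_1+d'}.
\]
This is at most $q^d$ unless $d_1=d'=2$. In that case either $A_1$ is
almost simple, or $A_1\leq\SSS_4$ and $q\geq3$. So $k(A_1)\leq q+2$, and
$k(H)<f(q+2)q^2\leq q^4$.

From now on $d=d_1$, so that $A/Z=A_1$.

\medskip
II. Suppose that $J_1$ has type (a). By induction $k(K)<d^2$, so
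\eqref{eq:sum} gives
\[
k(A_1)\leq d^2+(d^2-2)d^2/2=d^4/2.
\]
Since $r$ divides $q-1$, we have $f(q-1)d^4/2<q^d$ whenever $d\geq4$ and
$(d,q)\neq(4,3)$.

If $(d,q)=(4,3)$, then the irreducible group $K$ lies in $\SSS_5$ or
$\SSS_3\wr\SSS_2$ and has order divisible by $5$ or $9$. It therefore has
at most four orbits on $\Irr(U)$. Each of its subgroups has at most nine
classes, so $k(H)\leq2\cdot4\cdot9<81$.

If $d=3$, then $K$ is $1$, $C_2$, $C_4$, $Q_8$ or $\SL_2(3)$. Summing over
the orbits on $\Irr(U)$ gives $k(A_1)\leq10$, and $10f(q-1)<q^3$ as
$q\geq4$. If $d=2$, then $k(A_1)\leq5$, and $5f(q-1)<q^2$ for odd
$q\geq5$. For $q=3$ we have $Q_8\leq H\leq\GL_2(3)$ and $k(H)\leq8$.

\medskip
III. Suppose that $J_1$ has type (b) with $a\geq2$. A subgroup of $\SSS_a$
has at most $2^{a-1}$ classes \cite{LP}. Thus
$k(H)\leq f(q-1)2^{a-1}\beta^a$, where $\beta$ is the largest class number
of the $a$ almost simple factors. If $e\geq3$, then $\beta<q^e$ by
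induction, and $k(H)<q^{ea+a+1}\leq q^{e^a}$.

Let $e=2$, so that $q\geq4$ and $\beta\leq q+(2,q-1)$. For $a\geq3$ we get
$k(H)<q^{2a+2}\leq q^{2^a}$. For $a=2$ we have $2f(q-1)\beta^2<q^4$ unless
$q=4$. In that case $A_1$ is $\AAA_5^2$ or $\AAA_5\wr\SSS_2$, and
$k(H)\leq6\cdot25<4^4$.

\medskip
IV. Suppose finally that $J_1=ZL$ with $L$ quasisimple. Let $Q=\bC_H(L)$,
so that $Q\cap A=Z$ and $H/Q$ is almost simple. Let $F_1$, of order $q_1$,
be the fixed field of $Q$ in $F$. By Galois descent, the fixed ring of $Q$
in $F[L]\cong M_d(F)$ is isomorphic to $M_d(F_1)$. This ring contains $L$,
and the action of $H$ on it embeds $H/Q$ in $\PGamL_d(q_1)$ with
absolutely irreducible socle. The image of a primitive idempotent of the
ring is an $F$-line in $W$ on which $Q$ acts faithfully. Hence
$Q\leq\GamL_1(q)$ and $k(Q)\leq q-1$.

If $q_1<q$, then Lemma~\ref{lem:as}(i) gives
$k(H/Q)\leq2\pi_d(q_1)\leq\pi_d(q)$. If $q_1=q$ and $L\neq\SL_d(q)$, it
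gives $k(H/Q)\leq\pi_d(q)$ directly. In both cases $k(H)\leq q^d-1$. If
$L=\SL_d(q)$, we apply Lemma~\ref{lem:SL}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $V$ be the direct sum of the $G$-composition factors of $P/\Phi(P)$. A
$p'$-element acting trivially on $V$ centralizes $P$, so $\bC_G(V)=P$.
Theorem~\ref{thm:A} now applies to $G/P$. The last assertion holds because
$P$ acts trivially on every simple module in characteristic $p$.
\end{proof}

\section{Large primitive modules}\label{sec:large}

To apply Theorem~\ref{thm:wreath} to $GV$, we must bound $k(NW)$ for all
subnormal subgroups $N$ of a primitive group $H$. Such a subgroup need not
be primitive, or even irreducible. We keep Notation~\ref{not:prim}. The
word \emph{component} refers to the groups $L_j$ occurring there, and $E$
denotes their product. The symbol $o(1)$ refers to $|W|\to\infty$.

\begin{lem}\label{lem:kappa}
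We have $|H:ZE|\leq|W|^{o(1)}$ and $\kappa(H)\leq|W|^{1+o(1)}$.
\end{lem}

\begin{proof}
Put $\lambda=\log_2|W|$, so that $d,f\leq\lambda$. The groups $A_i$ of
type (a) have orders whose product is at most $d^{2\log_2d+3}$. There are
$c\leq\log_2d$ components, and each of their simple quotients $S_j$
satisfies $|\mathrm{Out}(S_j)|\leq3\lambda$ by \cite[Lemma~7.7]{GMP}.
Hence
\[
|H:ZE|\leq f\,d^{2\log_2d+3}\,c!\,(3\lambda)^c=|W|^{o(1)}.
\]
The degrees $e_j$ of the components satisfy $\sum_j(e_j-1)\leq d-1$, and
$k(S_j)\leq4q^{e_j-1}$ by Lemma~\ref{lem:as}(i). So
$\kappa(ZE)\leq4^cq^d\leq d^2|W|$.
\end{proof}

Bounding fixed spaces by means of generation is a familiar device in this
subject; see for instance \cite{GT}. We use the theorem of Liebeck and
Shalev \cite[Theorem~1.1]{LS} in the following form. There is an absolute
integer $m_0$ such that $\mathcal C^{m_0}=S$ for every normal subset
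$\mathcal C$ of a nonabelian finite simple group $S$ with
$|\mathcal C|\geq|S|^{1/8}$. Fix $\epsilon=1/(9m_0)$. For $N\leq H$ put
\[
\cB(N)=\{g\in N:\ |W:\bC_W(g)|\leq|W|^\epsilon\}.
\]

\begin{lem}\label{lem:support}
If $N$ is subnormal in $H$, then $|\cB(N)|\leq|N|^{1/4}$.
\end{lem}

\begin{proof}
Write $|W:\bC_W(g)|=|W|^{\nu(g)}$. Then $\nu(gh)\leq\nu(g)+\nu(h)$ and
$\nu([x,g])\leq2\nu(g)$, while $\nu(z)=1$ for $1\neq z\in F^\times$. Let
$g\in\cB(N)$. Its commutators with $F^\times$ are scalars with $\nu<1$, so
$g\in A$. If $J_i$ has type (a) and $x,x'\in J_i$, then for the same
reason $[[x,g],x']=1$. Thus $[x,g]\in Z$, and so $[x,g]=1$.

Let $L$ be a component with simple quotient $S$, and let $\mathcal C$ be
the image in $S$ of $\{x\in L:\nu(x)\leq4\epsilon\}$. Suppose that
$|\mathcal C|\geq|S|^{1/8}$. Since $S$ is $2$-generated, $L$ is then
generated by two elements with $\nu\leq4m_0\epsilon<1/2$. This is
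impossible, because $F[L]$ is simple and so $\bC_W(L)=0$. Hence
$|\mathcal C|<|S|^{1/8}$.

If $L^g\neq L$, then $[[x,g],x']=[x^{-1},x']$ for $x,x'\in L$, so
$\mathcal C$ contains every commutator. But every element of $S$ is a
commutator \cite{LOST}. Thus $g$ normalizes $L$. Its action on $S$, and
hence on $L$, is determined by its commutators with two fixed generators
of $S$. These lie in $\mathcal C$, so there are at most $|S|^{1/4}$
possible actions. If $L\not\leq N$, then the subnormal subgroup $N$
centralizes $L$.

It follows that $\cB(N)$ induces at most $|N|^{1/4}$ automorphisms of
$J_1\cdots J_l$. Two elements inducing the same automorphism differ by a
scalar with $\nu\leq2\epsilon$, so they are equal.
\end{proof}

By \eqref{eq:split} and Lemma~\ref{lem:support}, every subnormal subgroup
$N$ of $H$ satisfies
\begin{equation}\label{eq:main}
k(NW)\leq\frac{|W|}{|N|^{1/2}}+2\sum_g|\bC_W(g)|,
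\end{equation}
where $g$ runs over representatives of the classes of $N$ outside $\cB(N)$.

\begin{prop}\label{prop:s}
Let $|W|$ be sufficiently large and let $N$ be subnormal in $H$. Then
$k(NW)\leq|W|$, unless $d\geq2$ and $N=\GL_d(q)$.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $|W|\to\infty$.
By \eqref{eq:meta} and Lemma~\ref{lem:SL}(iii), we may assume that
$d\geq2$ and $\SL_d(q)\not\leq N$. Clearly $N\neq1$, so \eqref{eq:main}
gives
\begin{equation}\label{eq:many}
k(N)\geq|W|^\epsilon/7.
\end{equation}
We pass to subsequences freely. In particular, we may assume that $d$ is
constant or tends to infinity. In both cases we shall reach the
contradiction $k(NW)=o(|W|)$.

\medskip
I. Suppose that $d$ is constant, so that $q\to\infty$. Implied constants
may depend on the sequence. We may assume that each component has either
bounded order or order tending to infinity. Those of the second kind are
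of Lie type in characteristic $p$ and of bounded rank
\cite[Sections~5.3 and~5.4]{KL}. Each is a central quotient of the group
of fixed points of a Steinberg endomorphism of a simply connected simple
algebraic group.

Let $E_0$ be the product of those components of the second kind which lie
in $N$, and put $N_0=(N\cap Z)E_0$. Since $N$ centralizes the components
it does not contain, Lemma~\ref{lem:kappa} gives $|N:N_0|\leq q^{o(1)}$.
So eventually $|N_0|\geq q^\epsilon$, by \eqref{eq:many}. In view of
\eqref{eq:split} with $\cB=\{1\}$, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_g|\bC_W(g)|=O(|W|q^{-1/2}),
\end{equation}
where $g$ runs over representatives of the nontrivial classes of $N_0$.

A finite reductive group of bounded rank has boundedly many classes of
maximal tori and boundedly many unipotent classes \cite{Ca}. So every
$p'$-element of $N_0$ is conjugate into one of $O(1)$ abelian $p'$-groups
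$T$, each a product of $N\cap Z$ with maximal tori of the factors of
$E_0$. Moreover, only $O(1)$ classes of $N_0$ have their $p'$-parts in a
given class. Nontrivial unipotent classes contribute $O(|W|/q)$ to
\eqref{eq:goal}. It remains to bound $\sum_{1\neq g\in T}|\bC_W(g)|$.

Write $W$ as a direct sum of irreducible $FT$-modules $U_i$. For a set $I$
of indices, let $T_I$ be the subgroup acting trivially on all $U_i$ with
$i\notin I$. If $j\in I$, then
$|T_I|\leq|T_{\{j\}}|\prod_{i\in I\setminus\{j\}}|U_i|$. Therefore
\[
\sum_{1\neq g\in T}\frac{|\bC_W(g)|}{|W|}
\leq\sum_{I\neq\emptyset}\frac{|T_I|}{\prod_{i\in I}|U_i|}
\leq2^d\max_j\frac{|T_{\{j\}}|}{|U_j|}.
\]
Fix $j$ and let $m=\dim_FU_j$. The group $T_{\{j\}}$ is cyclic. A
generator $g$ has eigenvalues
\[
(\lambda_1,\dots,\lambda_d)=(\zeta,\zeta^q,\dots,\zeta^{q^{m-1}},1,\dots,1),
\]
where $\zeta$ has order $|T_{\{j\}}|$. We must show that this order is
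$O(q^{m-1/2})$. This is true if there is a relation
\begin{equation}\label{eq:rel}
\prod_i\lambda_i^{c_i}=1\quad\text{with integers } c_i=O(1)\text{ and } c_1\neq0,
\end{equation}
for then the order divides $\sum_{i\leq m}c_iq^{i-1}$, which is nonzero
for large $q$.

Since $F[E_0]$ is a matrix algebra over $F$, Steinberg's tensor product
theorem gives
$W\otimes_F\overline F=M_0\otimes M_1\otimes\cdots\otimes M_c$. Here $E_0$
acts trivially on $M_0$, and each other factor is a Frobenius twist of a
nontrivial restricted irreducible module for one of the algebraic groups.
If $c=0$, then $\lambda_1=\lambda_2$. If two of the factors have dimension
greater than $1$, then
$\lambda_1\lambda_i=\lambda_{i'}\lambda_{i''}$ for four distinct indices
$1,i,i',i''$. In both cases \eqref{eq:rel} holds.

So assume that $W\otimes_F\overline F=M_1$, for an algebraic group of rank
$\rho$. The coefficients of the restricted highest weight are less than
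$d$, so the list of weights of the untwisted module has $O(1)$
possibilities. If $d>\rho+1$, these weights are affinely dependent, and
each occurs in some affine relation. Indeed, a nonextremal weight is a
convex combination of extremal ones, and the Weyl group is transitive on
the extremal weights. An integral affine relation among the weights gives
a multiplicative relation among the eigenvalues which is unaffected by
scalars. So \eqref{eq:rel} holds again.

If $d\leq\rho+1$, then $E_0$ is $\SL_d(q_0)$, or $\SU_d(q_0)$ with
$d\geq3$, acting on its natural module up to an automorphism. Its traces
lie in $F$ and $E_0\neq\SL_d(q)$, so $q_0\leq\sqrt q$. For $m=d$ we use
$|T|\leq(q-1)(q_0+1)^{d-1}=O(q^{d-1/2})$. For $m<d$, the set of ratios
$\lambda_i/\lambda_{i'}$ contains $\zeta$. It is closed under taking
$q_0$-th powers, because $g$ is a scalar multiple of an element of $E_0$.
Thus $\zeta^{q_0-\alpha+\beta}=1$ for some
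$\alpha,\beta\in\{0,1,q,\dots,q^{m-1}\}$. The exponent is nonzero modulo
$q$ and is $O(q^{m-1/2})$. This proves \eqref{eq:goal}.

\medskip
II. Suppose that $d\to\infty$. Then $|Z|\leq|W|^{o(1)}$. There are at most
$\log_2d$ components, and those of degree at most $\sqrt d$ together
contribute a factor $|W|^{o(1)}$ to $\kappa(H)$, by Lemma~\ref{lem:as}(i).
So Lemma~\ref{lem:kappa} and \eqref{eq:many} show that there is a
component $L$ of degree $e>\sqrt d$. It is unique, and its simple quotient
$S$ satisfies $\kappa(H)\leq k(S)|W|^{o(1)}$. By \eqref{eq:many} again,
$N$ cannot centralize $L$, and
\[
L\leq N,\qquad k(N/L)\leq|W|^{o(1)},\qquad k(S)\geq|W|^{\epsilon-o(1)}.
\]
It is now enough to prove that $k(LW)\leq|W|^{1-\epsilon/2+o(1)}$.

If $S=\AAA_m$, then $m\leq d+2$ and $k(S)\leq\exp(O(\sqrt d))$, which is
too small. So $S$ is of Lie type, of untwisted rank $\rho$ over $\FF_u$
say, and $k(S)=O(u^\rho)$ by \cite[Corollary~1.2]{FG1}. In cross
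characteristic the Landazuri--Seitz bounds \cite[5.3.9]{KL} give
$u^\rho\leq d^{O(1)}$, which is again too small. So $S$ has characteristic
$p$.

Write $u=q^x$. The representation of degree $e$ is written over $\FF_q$,
so $e\geq2^x$ by \cite[5.4.6 and 5.4.7]{KL}. Since eventually
$x\rho\geq\epsilon d/2$, we get $\rho\geq\epsilon d/(2\log_2d)$. Thus
$\rho\to\infty$ and $e=o(\rho^2)$. By \cite[5.4.11]{KL}, such a
representation is the natural one up to an automorphism. So $L$ is a
classical group with natural module $W_0=\FF_v^e$, where
$\FF_v\subseteq F$, and $W$ is the sum of $h$ copies of $W_0$ as an
$\FF_pL$-module. If $L=\SL_e(v)$, then $h\geq2$, since $L\neq\SL_d(q)$.

Consider the elements of $L$ whose fixed space on $W_0$ has codimension
$j$. Their characteristic polynomials have $1$ as a root of multiplicity
at least $e-j$. This leaves at most $v^j$ polynomials for $\SL_e(v)$, and
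at most $2v^{j/2}$ when $L$ preserves a form. In every case there are at
most $2v^{hj/2}$.

Suppose that such a polynomial has $w$ distinct irreducible factors, with
multiplicities $m_1,\dots,m_w$. A general linear group or full isometry
group of dimension $m$ has $\exp(O(\sqrt m))$ unipotent classes; see
\cite{Wa} and \cite[Section~3]{FG1}. The index of $L$ in the corresponding
such group is $O(v)$. By the Jordan decomposition, the number of classes
of $L$ with the given polynomial is therefore at most
\[
O(v)\exp\Big(O\Big(\sum_i\sqrt{m_i}\Big)\Big)\leq O(v)\exp(O(\sqrt{we}))=v^{o(e)}.
\]
The last step is clear if $v\to\infty$, while $w=o(e)$ if $v$ is bounded.
Now \eqref{eq:main}, applied to $L$, gives
\[
k(LW)\leq\frac{|W|}{k(S)^{1/2}}+|W|^{1+o(1)}\sum_{j>\epsilon e}v^{-hj/2}
\leq|W|^{1-\epsilon/2+o(1)},
\]
as required.
\end{proof}

\section{Bounding $k(GV)$}\label{sec:kGV}

One more estimate is needed for Theorem~\ref{thm:B}.

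\begin{prop}\label{prop:t2}
If $(H,W)$ is a primitive pair with $|W|$ sufficiently large, then
$t(HW,W)\leq|W|/3$.
\end{prop}

\begin{proof}
Let $D$, $y$ and $m$ be as in Definition~\ref{def:adm}. By
Lemmas~\ref{lem:cycle}(i) and~\ref{lem:kappa} we have
$k_y(D)\leq|W|\kappa(H)\leq|W|^{2+o(1)}$, which suffices for $m\geq3$.

Let $m=2$. Then $D=D_0(W_1\oplus W_2)$, where $W_1$ and $W_2$ are copies
of $W$ and $D_0\leq H\times H$. Let $Y_i$ be the projections of $D_0$, and
let $N_i$ be its intersections with the two factors. These groups are
subnormal in $H$, so $k(N_iW)$ and $k(Y_iW)$ are at most $2|W|$ by
Proposition~\ref{prop:s} and \eqref{eq:agl}. If $k(Y_1/N_1)\leq|W|/18$,
then Lemma~\ref{lem:cycle}(ii) gives
\[
k_y(D)\leq k(N_1W)\,k(Y_1/N_1)\leq|W|^2/9.
\]

Suppose instead that $k(Y_1/N_1)>|W|/18$. As $Y_2/N_2\cong Y_1/N_1$, we
have $|Y_2|>|W|/18$ and $k(N_2)\leq\kappa(H)/k(Y_2/N_2)\leq|W|^{o(1)}$. We
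estimate $k(D)$ by Lemma~\ref{lem:count}(ii), using the normal subgroup
$W_2$. The pairs in which some entry maps to $Y_2\setminus\cB(Y_2)$
contribute at most
\[
|W|^{1-\epsilon}k(D/W_2)\leq|W|^{1-\epsilon}k(N_2)k(Y_1W)\leq|W|^{2-\epsilon+o(1)}.
\]
The kernel of $D/W_2\to Y_2$ is $N_1W_1$. So at most $|N_1W|\,k(N_1W)$
commuting pairs of $D/W_2$ lie over any given pair of elements of $Y_2$.
By Lemma~\ref{lem:support}, the remaining pairs therefore contribute at
most
\[
|W|\,k(N_1W)\frac{|\cB(Y_2)|^2}{|Y_2|}\leq\frac{2|W|^2}{|Y_2|^{1/2}}=O(|W|^{3/2}).
\]
Hence $k_y(D)\leq k(D)=o(|W|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $C\geq7$ so that Propositions~\ref{prop:s} and~\ref{prop:t2} hold
for $|W|\geq C$. Let $G_i=\bC_G(V_1\oplus\cdots\oplus V_i)$, with $G_0=G$,
and put $Q_i=G_{i-1}/G_i$. The groups
$G_i(V_{i+1}\oplus\cdots\oplus V_r)$ form a normal series of $GV$ with
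factors $Q_iV_i$. So it suffices to show that
$k(Q_iV_i)\leq\mu_i^{n_i}$.

The group $Q_i$ is normal in the group induced by $G$ on $V_i$. Thus
$k(Q_iV_i)<|V_i|^2$ by Theorem~\ref{thm:A}, which settles the case
$|W_i|<C$. Otherwise take $X=H_iW_i$ and $R=W_i$. Then $Q_iV_i$ embeds in
$X\wr\SSS_{n_i}$ and meets $X^{n_i}$ in an admissible subgroup.
Proposition~\ref{prop:s} and \eqref{eq:agl} give $s\leq\mu_i$, and
Proposition~\ref{prop:t2} gives $t\leq\mu_i/3$. The result follows from
Theorem~\ref{thm:wreath}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The first assertion holds because $\mu_i\leq C|W_i|$ and
$\sum_in_i\leq n$. If $p\geq C$, then $|W_i|\geq C$ for all $i$, and (i)
follows.

For (ii), put $\eta=(1+p^{-1}-p^{-2})^{1/2}$. We must show that
$\mu_i\leq|W_i|\,\eta^{\dim W_i}$, with dimensions over $\FF_p$. Only
general linear pairs need attention. In dimension $2$ we have equality,
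since $k(\AGL_2(p))=p^2+p-1$. In dimension at least $3$ the claim follows
from \eqref{eq:agl}, because $p/(p-1)\leq\eta^3$ for $p\geq7$.
\end{proof}

\end{document}
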